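\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pf}{\noindent\textbf{Proof}: }
\newcommand{\pfof}[1]{\noindent\textbf{Proof} of #1: }
\newcommand{\fin}{\ $\blacksquare$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Heights on vector extensions and differential Galois groups]{Heights on vector extensions of abelian varieties and applications to the specialization of differential Galois groups}
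\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a linear differential equation depending algebraically on parameters, Hrushovski and Feng--Wibmer showed that many specializations preserve its Galois group. We prove that almost all algebraic specializations of bounded height do so, with no restriction on their degree over $\Q$: the exceptional parameters of height at most $H$ lie on a hypersurface of degree at most $H^c$. The proof rests on a bound for linear relations in the universal vector extension of an abelian variety which depends on the absolute height alone. The same method gives the relative Manin--Mumford statement for extensions by $\Ga$ of abelian schemes of any dimension over $\overline{\Q}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k=\overline{\Q}$ and let $S\subset\mathbb{A}^l$ be an irreducible affine variety over $k$. A family of linear differential equations over $S$ is a system
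\begin{equation}\label{ode}
y'=My,\qquad M\in \mathrm{Mat}_n\big(k[S][x,1/q]\big),\quad q\in k[S][x].
\end{equation}
After translating $x$ and shrinking $S$, we may suppose that $q(0)$ is invertible. There is then a unique fundamental matrix $\Phi\in\GL_n\big(k[S][[x]]\big)$ with $\Phi(0)=I$. It realizes the differential Galois group of the generic equation as an algebraic subgroup $G\subset \GL_n$ defined over $k(S)$. Let $\bG$ be the closure of $G$ in $S\times\GL_n$. For $s\in S(k)$, the specialized equation has its own Galois group $G(s)\subset \GL_n$. We say that $s$ is \emph{exceptional} if $G(s)\neq \bG_s$.

On a dense open set we have $G(s)\subset\bG_s$ (cf.\ \cite{Kat}, 2.4), but the exceptional set need not be constructible. For $y'=(s/x)y$ it is $\Q$. Fixing the local exponents does not remove the difficulty, because of the torsion points of Jacobians (cf.\ \cite{Sin}).

Hrushovski proved that non-exceptional parameters exist in abundance (\cite{Hru}, Section V). Feng and Wibmer gave a general form of this theorem and used it to prove Matzat's conjecture \cite{FW}. In both works the good parameters are obtained by asking that specialization be injective on certain finitely generated subgroups of $\Ga$ and of a Jacobian. When $[\Q(s):\Q]$ is bounded, the condition on the Jacobian rarely fails \cite{Mas}. Over $k$, however, it can fail on a Zariski dense set of bounded height: a non-torsion section of a non-isotrivial elliptic surface takes infinitely many torsion values, at parameters of bounded height \cite{Sil}. These results therefore leave open whether the exceptional parameters of bounded height can be Zariski dense.

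In this paper we show that they cannot. Throughout, \emph{height} means absolute multiplicative Weil height, and $H\geq 2$ is a real number.

\begin{thm}\label{main}
For every family \eqref{ode} there is a constant $c$ with the following property. For every $H$, there is a polynomial of degree at most $H^c$, not identically zero on $S$, which vanishes at all exceptional points of $S(k)$ of height at most $H$.
\end{thm}

If $S$ is a curve, there are thus only $O(H^c)$ exceptional algebraic parameters of height at most $H$. For instance, if $S$ is open in the affine line, only finitely many roots of unity are exceptional. The equation $y'=(s/x)y$ shows that a power of $H$ is needed. Applying the theorem to a universal family, we obtain

\begin{cor}\label{bounded}
Given $n$, $d$ and $H$, there is an integer $D$ with the following property. Let $M\in\mathrm{Mat}_n\big(k(x)\big)$ have entries of degree at most $d$, with coefficients of height at most $H$. Then the Zariski closure of the graph of a fundamental matrix of $y'=My$ has degree at most $D$. In particular, the Galois group has at most $D$ components, and every algebraic solution has degree at most $D$ over $k(x)$.
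\end{cor}

The point is that $D$ does not depend on the number field generated by the coefficients. The usual bounds do, since they go through the torsion of a Jacobian over that field.

To remove this dependence we replace the Jacobian by the group of line bundles with connection, which is its universal vector extension. We show that, for the purpose of bounding relations, this group behaves like $\Ga$.

\begin{thm}\label{vector}
Let $\A\to S$ be an abelian scheme and let $\A^\natural$ be its universal vector extension, embedded in a projective space. For every $r\geq1$ there is a constant $c$ such that the following holds for every $H$.
\begin{enumerate}
\item\label{multiple} Let $P\in\A^\natural(k)$. If $P$ and $NP$ have height at most $H$ for some integer $N\geq H^c$, then $P$ is a torsion point of order at most $H^c$.
\item\label{relation} Let $P_1,\ldots,P_r\in\A^\natural(k)$ be points of height at most $H$ in the same fiber. If they are linearly dependent over $\Z$, then $\sum m_iP_i=0$ for some integers with $0<\max|m_i|\leq H^c$.
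\end{enumerate}
\end{thm}

In particular, every torsion point of $\A^\natural$ of large order $N$ has height at least $N^{1/c}$. On a fixed commutative group, P.~B.~Cohen bounded these heights from above by a power of $N$ and showed that they can be unbounded \cite{Coh}. Theorem \ref{vector} is false for $\A$ itself, since all torsion points of a fiber have bounded height.

The main difficulty is to obtain a gain at \emph{every} archimedean place, because a gain at a single place is divided by the degree of the field. At each such place, the first multiples of the point $P$ in \eqref{multiple} lie in a thin tube around the maximal compact subgroup. We show that on this tube a large space of algebraic functions is well approximated by a space of half its dimension (Lemma \ref{approx}). This is used in an interpolation determinant in the manner of Laurent \cite{Lau} and Bombieri--Pila \cite{BP}, and we conclude with Philippon's zero estimate \cite{Phi}. The maximal compact subgroups at all archimedean places were considered earlier, for a different question, by Bost and K\"unnemann \cite{BK}. The group-theoretic part of the proof of Theorem \ref{main} follows Hrushovski.

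As a second application, we consider torsion points on subvarieties.

\begin{thm}\label{rmm}
Let $\G$ be an extension by $\Ga$ of an abelian scheme $\A\to S$ of relative dimension $g\geq1$. Let $W\subset\G$ be an irreducible subvariety over $k$ such that $\bigcup_{N\in\Z}[N]W$ is Zariski dense in $\G$. If the torsion points are Zariski dense in $W$, then $\dim W\geq g+1$.
\end{thm}

The case $g=1$ is due to Schmidt \cite{Sch}, and curves were studied further by Masser and Zannier \cite{MZ}. The corresponding statement for $\A$ is the theorem of Gao and Habegger \cite{GH}, which we use together with the height inequality of \cite{DGH}.

\section{Heights on vector extensions}

\subsection{The additive coordinate}\label{setup}

We write $h$ for the logarithmic height. The letter $c$ denotes positive constants which depend only on the family under study and may change from line to line. A morphism of quasi-projective varieties sends points of height at most $H$ to points of height at most $H^c$, and for a finite morphism the converse also holds. Hence the choice of embeddings is irrelevant. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $w_v=[K_v:\Q_v]/[K:\Q]$. The archimedean weights add up to $1$.

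Let $\A\to S$ be an abelian scheme of relative dimension $g$, let $\G$ be an extension of $\A$ by $\Ga$, and write $P\mapsto\bar P$ for the projection. By noetherian induction, we are free to shrink $S$ in this section. So we fix a line bundle $\LL$ on $\A$ which is the cube of a symmetric, relatively ample one, such that $[2]^*\LL\cong\LL^4$ and $H^0(\A,\LL)$ is free with basis $\theta_0,\ldots,\theta_\nu$. The fibers of $\A$ are then projectively normal in $\mathbb{P}^\nu$. As $H^1(\A,\LL)=0$, there are sections $\tau_i$ of the pull-back of $\LL$ to $\G$ such that
\[
\tau_i(P+u)=\tau_i(P)+u\,\theta_i(P),\qquad u\in\Ga .
\]
We embed $\G$ in $S\times\mathbb{P}^{2\nu+1}$ by $(\theta:\tau)$. Let $K$ be a number field over which these data are defined. For a place $v$ we put $|\theta|_v=\max_i|\theta_i|_v$ and
\[
t_v(P):=\tau_i(P)/\theta_i(P),
\]
where $i$ is the first index with $|\theta_i(P)|_v=|\theta(P)|_v$.

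\begin{lem}\label{local}
Let $s\in S(K)$ have height at most $H$. There are numbers $c_v\geq1$, almost all equal to $1$ and at least $2$ when $v$ is archimedean, such that $\sum_v w_v\log c_v\leq c\log H$ and, for all $P,Q\in\G_s(\overline{K_v})$,
\begin{enumerate}
\item[(i)] $|\tau_j(P)-t_v(P)\theta_j(P)|_v\leq c_v|\theta(P)|_v$ for every $j$;
\item[(ii)] $|t_v(P+Q)-t_v(P)-t_v(Q)|_v\leq c_v$;
\item[(iii)] $c_v^{-1}|\theta(P)|_v^4\leq|\theta(2P)|_v\leq c_v|\theta(P)|_v^4$.
\end{enumerate}
\end{lem}

\pf On a projective $S$-scheme, consider a line bundle generated by sections $\sigma_j$. Any other section $\sigma$ satisfies a homogeneous equation of integral dependence over the $k[S]$-algebra generated by the $\sigma_j$. Hence
\[
|\sigma|_v\leq\gamma_v\max(1,|s|_v)^c\max_j|\sigma_j|_v
\]
on the fiber at $s$. Here $\gamma_v$ depends only on the place induced by $v$ on a fixed number field, and is $1$ for almost all $v$. For (i), apply this to $\tau_j\theta_i-\tau_i\theta_j$, which is $\Ga$-invariant and so comes from $\A$. For (ii), apply it to
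\[
\theta_e(P+Q)\theta_i(P)\theta_j(Q)\Big(\frac{\tau_e}{\theta_e}(P+Q)-\frac{\tau_i}{\theta_i}(P)-\frac{\tau_j}{\theta_j}(Q)\Big),
\]
which comes from $\A\times_S\A$. For (iii), apply it to the two generating systems $([2]^*\theta_i)$ and $(\theta_i^4)$.\fin

Let $\hat h$ be the N\'eron--Tate height attached to $\LL$. Telescoping (iii) and then using (i), we obtain, for $s$ of height at most $H$ and $P\in\G_s(K)$,
\begin{equation}\label{heights}
h(\bar P)=\hat h(\bar P)+O(\log H),\qquad
h(P)=\hat h(\bar P)+\sum_v w_v\log^+|t_v(P)|_v+O(\log H).
\end{equation}
Inequality (ii) has the following consequences.
\begin{itemize}
\item If $v$ is finite and $T\geq c_v$, the set $\{|t_v|_v\leq T\}$ is a subgroup.
\item If $v$ is archimedean, $\hat t_v(P):=\lim_j 2^{-j}t_v(2^jP)$ is a homomorphism $\G_s(\C)\to\C$, and $|\hat t_v-t_v|\leq c_v$.
\end{itemize}

\subsection{Points with a multiple of small height}

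For an abelian subvariety $B\subset\A_s$, we denote by $\G_B$ its inverse image in $\G_s$.

\begin{prop}\label{key}
There is a constant $c$ with the following property. Let $P\in\G_s(k)$, and suppose that $P$ and $NP$ have height at most $H$ in $\G$ for some integer $N\geq H^c$. Then there are an integer $1\leq e\leq H^c$ and an abelian subvariety $B\subset \A_s$ of degree at most $H^c$ such that $e\bar P\in B$ and the extension $\G_B$ is split.
\end{prop}

The proof requires two lemmas and is given after them. The first one is purely analytic.

Let $B=V/\Lambda$ be a complex abelian variety with a Riemann form $\langle\cdot,\cdot\rangle$, linear in the first variable. Every extension of $B$ by $\Ga$ can be written as
\begin{equation}\label{unif}
(V\times\C)\big/\{(\lambda,\ell(\lambda)):\lambda\in\Lambda\},\qquad \ell(z)=\langle\xi,z\rangle,
\end{equation}
for some $\xi\in V$. Let $\mathcal{M}$ be a line bundle on $B$ with Appell--Humbert data $(a\langle\cdot,\cdot\rangle,\chi)$, where $a\geq 1$. For $u\in V$ and $F$ holomorphic on $V\times\C$, we put
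\[
(U_uF)(z,w)=F\big(z+u,w+\ell(u)\big)\exp\big(-\pi a\langle z,u\rangle-\tfrac{\pi}{2}a\langle u,u\rangle\big).
\]
The sections of the pull-back of $\mathcal{M}$ to \eqref{unif} are the $F$ such that $U_\lambda F=\chi(\lambda)F$ for $\lambda\in\Lambda$. Let $\E_j$ be the space of those which are polynomials of degree less than $j$ in $w$. Taking leading coefficients shows that $\dim\E_j\leq j\,h^0(\mathcal{M})$. We define
\[
\|F\|(z,w)=|F(z,w)|e^{-\pi a\langle z,z\rangle/2},\qquad \|F\|_\rho=\sup_{|w-\ell(z)|\leq\rho}\|F\|(z,w).
\]
Then $\|U_uF\|(z,w)=\|F\|(z+u,w+\ell(u))$.

\begin{lem}\label{approx}
\begin{enumerate}
\item\label{ap1} Let $1\leq J\leq b$ be integers, and let $0<\rho\leq1$ satisfy $|\xi|\sqrt{b/a}\leq\rho$. For every $F\in\E_{b+1}$ there is $F^\flat\in\E_J$ with
\[
\|F-F^\flat\|_\rho\leq 400^b\rho^J\|F\|_2 .
\]
\item\label{ap2} If $a=1$ and $F=F_1(z)w+F_0(z)\in\E_2$, then $|\xi|\,|F_1(0)|\leq e^{\pi/2}\|F\|_0$.
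\end{enumerate}
\end{lem}

\pf Put $\nabla=(\pi a)^{-1}\partial_\xi$ and $\mathsf{D}=w-\nabla$. A direct computation shows that $\mathsf{D}$ commutes with every $U_u$. Write $F=\sum_j F_j(z)w^j$. Since $w=\mathsf{D}+\nabla$ and these two operators commute,
\[
F=\sum_{j=0}^b\mathsf{D}^j\vartheta_j,\qquad \vartheta_j(z)=\sum_{i=0}^{b-j}\binom{j+i}{j}\nabla^iF_{j+i}(z).
\]
Such an expansion, with the $\vartheta_j$ independent of $w$, is unique. Hence it is compatible with the $U_u$. In particular, each $\vartheta_j$ is a section of $\mathcal{M}$. We take $F^\flat=\sum_{j<J}\mathsf{D}^j\vartheta_j$.

Let $\mathbb{D}=\{z\in\C\xi:\langle z,z\rangle\leq b/a\}$. For a holomorphic function $\phi$ on $V$ and $i\leq b$, Cauchy's inequality and $i!\leq b^i$ give
\begin{equation}\label{cauchy}
|\nabla^i\phi(0)|\leq\rho^i\sup_{\mathbb{D}}|\phi| .
\end{equation}
On $\mathbb{D}$ we have $|\ell|\leq1$. So Cauchy's inequality on the circle $|w|=1$ gives $|F_j|\leq e^{\pi b/2}\|F\|_2$ there. By \eqref{cauchy},
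\[
|\vartheta_j(0)|\leq 2^{b+1}e^{\pi b/2}\|F\|_2 .
\]
The same estimate for all the $U_uF$ shows that this number bounds $\sup\|\vartheta_j\|$. Using \eqref{cauchy} again, for $|w|\leq\rho$ we find
\[
|\mathsf{D}^j\vartheta_j(0,w)|\leq(2\rho)^je^{\pi b/2}\sup\|\vartheta_j\| .
\]
We translate by the $U_u$ once more and sum over $J\leq j\leq b$. This yields \eqref{ap1}, because $4^{b+1}e^{\pi b}\leq400^b$.

For \eqref{ap2} we may suppose $\xi\neq0$. With $u=\xi/|\xi|$, the mean of $\zeta F\big(\zeta u,\ell(\zeta u)\big)$ over the circle $|\zeta|=1$ equals $|\xi|F_1(0)$.\fin

\begin{rem}
On the compact subgroup $w=\ell(z)$, the operator $\mathsf{D}$ is the classical raising operator, and the expansion above is the decomposition into Landau levels.
\end{rem}

\begin{lem}\label{auxiliary}
There is a constant $c_1\geq1$ with the following property. Suppose that $P\in\G_s(k)$ and $NP$ have height at most $H$, where $N\geq1$, and put $m=\lceil H^{c_1}\rceil$. Let $B\subset\A_s$ be a nonzero abelian subvariety of degree $\delta$. Then some form in $(\theta,\tau)$ of degree at most $(m\delta)^c$ does not vanish identically on $\G_B$, but vanishes on
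\[
\Sigma=\{jP:0\leq j\leq N/m\}\cap\G_B .
\]
\end{lem}

\pf Let $f=\dim B$. Under $Q\mapsto(Q,mQ)$ and the Segre embedding, $B$ has degree $J:=(m^2+1)^f\delta$. We put
\[
b=2\cdot3^gJ,\qquad a=b(m^2+2),\qquad \mathcal{M}=\LL^a|_B .
\]
Let $\mathcal{W}$ be the space of restrictions to $B$ of forms of bidegree $(b,b)$ in $\theta(Q)$ and $\theta(mQ)$. Projecting birationally onto a hypersurface of degree $J$ in $\mathbb{P}^{f+1}$, we see that
\[
\dim\mathcal{W}\geq\sum_{i=0}^{J-1}\binom{b-i+f}{f}\geq\frac{J(b/2)^f}{f!}\geq 3^{-g}\,\frac{a^f\delta}{f!}=3^{-g}h^0(\mathcal{M}).
\]
We may suppose that $\theta_0$ is not identically zero on $B$. Choose a basis of $\mathcal{W}$ consisting of monomials, and multiply its elements by $\tau_0^j\theta_0^{b-j}$, for $0\leq j\leq b$. This gives $R=(b+1)\dim\mathcal{W}$ linearly independent sections $F_1,\ldots,F_R$ of the pull-back of $\mathcal{M}$ to $\G_B$, with
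\begin{equation}\label{half}
J\,h^0(\mathcal{M})\leq R/2,\qquad \log R\leq cb .
\end{equation}
By projective normality, each $F_i$ is a form of degree $a\leq (m\delta)^c$ in $(\theta,\tau)$.

Suppose that no nontrivial combination of the $F_i$ vanishes on $\Sigma$. Then there are $Q_1,\ldots,Q_R\in\Sigma$ with $\Delta:=\det\big(F_i(Q_j)\big)\neq0$. Here we have chosen homogeneous coordinates for $Q_j$ and $m\bar Q_j$ in a number field $K$ over which everything is defined. Put
\[
\Delta_v=|\Delta|_v\prod_{j=1}^R|\theta(Q_j)|_v^{-2b}\,|\theta(mQ_j)|_v^{-b}.
\]
We have $\hat h(\bar Q_j)\leq\hat h(m\bar Q_j)\leq\hat h(N\bar P)\leq c\log H$. So the product formula and \eqref{heights} give
\begin{equation}\label{lower}
\sum_v w_v\log\Delta_v\geq-cbR\log H .
\end{equation}
Let $T_v=\max\big(c_v,|t_v(P)|_v,|t_v(NP)|_v\big)$. By \eqref{heights}, $\sum_v w_v\log T_v\leq c\log H$.

\underline{Finite places}: The point $Q_j$ is a multiple of $P$, so $|t_v(Q_j)|_v\leq T_v$. Lemma \ref{local} (i) then gives
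\begin{equation}\label{finite}
\Delta_v\leq T_v^{bR}.
\end{equation}

\underline{Archimedean places}: Put $\rho=10T_v^2/m$. We claim that
\begin{equation}\label{arch}
\Delta_v\leq R!\;T_v^{cbR}\rho^{JR/2}.
\end{equation}
As $\hat t_v$ is a homomorphism,
\[
|\hat t_v(Q_j)|\leq|\hat t_v(NP)|/m\leq2T_v/m\leq\rho .
\]
In particular $|t_v(Q_j)|\leq 3T_v$, so that $\Delta_v\leq R!\,(4T_v)^{bR}$. This proves \eqref{arch} if $\rho>1$.

Suppose that $\rho\leq1$. We write $\G_B(\C)$ as in \eqref{unif}, using the Riemann form of $\LL|_B$. The homomorphism $\hat t_v-(w-\ell(z))$ is bounded, by the compactness of $B(\C)$. Hence $\hat t_v=w-\ell(z)$. By Lemma \ref{local} (iii), the function $\psi=\log\max_i\|\theta_i\|$ on $B(\C)$ is such that $\psi(2Q)-4\psi(Q)$ differs from a constant by at most $\log c_v$. So its oscillation is at most $\frac23\log c_v$. After multiplying all the $\theta_i,\tau_i$ by one scalar, we have
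\begin{equation}\label{norms}
1\leq\max_i\|\theta_i\|\leq c_v,\qquad \|\tau_i\|\leq c_v\big(|\hat t_v|+2c_v\big).
\end{equation}
Choose $i$ with $\|\theta_i\|(0)\geq1$. Lemma \ref{approx} \eqref{ap2}, applied to $\tau_i$, gives $|\xi|\leq10c_v^2$. Since $\sqrt{b/a}\leq1/m$, the hypothesis of Lemma \ref{approx} \eqref{ap1} holds. By \eqref{norms}, $\|F_i\|_2\leq T_v^{cb}$. As $T_v\geq2$, we obtain decompositions
\[
F_i=F_i^\flat+F_i^\sharp,\qquad F_i^\flat\in\E_J,\qquad \|F_i^\flat\|_\rho\leq T_v^{cb},\qquad \|F_i^\sharp\|_\rho\leq T_v^{cb}\rho^J .
\]
We expand $\Delta$ by multilinearity into $2^R$ determinants. By \eqref{half}, $\dim\E_J\leq R/2$. So every nonzero term has at least $R/2$ rows of type $F_i^\sharp$. Together with the lower bound in \eqref{norms}, this proves \eqref{arch}.

Combining \eqref{half}, \eqref{lower}, \eqref{finite} and \eqref{arch}, we find $J\log m\leq cb\log H$. The constant depends neither on $B$ nor on $c_1$, and $b=2\cdot3^gJ$. This is a contradiction when $c_1$ is large.\fin

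\pfof{Proposition \ref{key}} We use the following case of \cite{Phi}, Th\'eor\`eme 2.1. Let $E$ be a connected commutative algebraic group of dimension $d$ in a projective space, and let $X\subset E$ be a finite set containing $0$. Suppose that a form of degree $D$ vanishes on the $d$-fold sum $X+\cdots+X$, but not on $E$. Then there is a connected algebraic subgroup $E'\neq E$ such that
\[
\#\big((X+E')/E'\big)\cdot\deg E'\leq(c'D)^d\deg E .
\]
Here $c'$ depends only on the degrees of a system of formulas for the group law. It can therefore be chosen uniformly for all the groups $\G_B$. Also $\deg\G_B\leq c\deg B$, by B\'ezout's theorem.

We start with $e=1$ and $B=\A_s$. Suppose that $e\bar P\in B$, that $\deg B=\delta$ and that $\G_B$ is not split. In particular $B\neq0$. Take the form of Lemma \ref{auxiliary}, of degree $D$, and put
\[
L=\lceil(c'D)^{g+1}\deg\G_B\rceil\leq(m\delta)^c,\qquad X=\{0,eP,\ldots,LeP\}.
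\]
If $(g+1)Le\leq N/m$, the zero estimate applies. It gives a proper connected subgroup $E'\subset\G_B$ of degree at most $L$, and an integer $1\leq e'\leq L$ with $e'eP\in E'$. The image $B'$ of $E'$ in $B$ has degree at most $L$. Moreover $B'\neq B$, since otherwise $E'$ would meet $\Ga$ trivially and split $\G_B$. We replace $(e,B)$ by $(e'e,B')$.

The process stops after at most $g$ steps, and all the numbers $e$, $\delta$, $L$ that occur are at most $H^c$. So the conditions on $N$ hold as soon as $N$ exceeds a fixed power of $H$.\fin

\subsection{Linear relations in the universal vector extension}

After shrinking $S$, we can write $\A^\natural$ as the fiber product over $\A$ of $g$ extensions $\G_1,\ldots,\G_g$ by $\Ga$, whose classes form a basis of $H^1(\A_s,\mathcal{O})$ for every $s$. We apply the preceding results to each of them.\medskip

\pfof{Theorem \ref{vector}} We prove \eqref{multiple} first. Proposition \ref{key} gives pairs $(e_i,B_i)$, for $1\leq i\leq g$. All the $\G_i$ split over the identity component $B$ of $\bigcap B_i$. Since $H^1(\A_s,\mathcal{O})\to H^1(B,\mathcal{O})$ is onto, $B=0$. By B\'ezout's theorem, $\bigcap B_i$ has at most $H^c$ elements. Hence $e\bar P=0$ for some $1\leq e\leq H^c$, and $eP$ is a vector $u\in\Ga^g$.

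In $\G_i$ we have $u_i=t_v(eP)-t_v(0)$ and $Nu_i=t_v(eNP)-t_v(0)$ for every $v$. By Lemma \ref{local} (ii) and \eqref{heights}, both numbers have height at most $H^c$. If $u_i\neq0$, so does their quotient $N$. For $N$ larger than this we get $eP=0$.

Now we prove \eqref{relation}. Let $\Gamma$ be the group generated by the $P_i$. We give $\Gamma\otimes\R$ the norm whose unit ball is $\{\sum x_iP_i:|x_i|\leq1\}$. Suppose that $Q\in\Gamma$ has norm at most $1$. Then $\hat h(\bar Q)^{1/2}\leq\sum\hat h(\bar P_i)^{1/2}$. In each $\G_j$ we also have
\[
|\hat t_v(Q)|\leq\sum_i|\hat t_v(P_i)|\quad(v\text{ archimedean}),\qquad
|t_v(Q)|_v\leq\max_i\big(c_v,|t_v(P_i)|_v\big)\quad(v\text{ finite}).
\]
By \eqref{heights}, $Q$ has height at most $H^c$. Using \eqref{multiple}, we find an integer $N\leq H^c$ such that every $Q\in\Gamma$ of norm at most $1/N$ is torsion, of order at most $N$.

Let $L=(4N)^r$. As $\dim\Gamma\otimes\R\leq r-1$, the ball of radius $L$ is covered by at most $(1+4LN)^{r-1}<(L+1)^r$ balls of radius $1/(2N)$. So two of the sums $\sum m_iP_i$ with $0\leq m_i\leq L$ fall in the same ball. Their difference is torsion of order at most $N$. This gives a nontrivial relation with coefficients at most $LN\leq H^c$.\fin

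\section{Specialization of differential Galois groups}

\subsection{Sparse sets and algebraic relations}

\begin{defn}
A subset of $S(k)$ is \emph{sparse} if there is a constant $c$ such that, for every $H$, its points of height at most $H$ are zeros of a polynomial of degree at most $H^c$ which is not identically zero on $S$.
\end{defn}

Proper closed subsets are sparse, and so are finite unions of sparse sets. If $S'$ is an irreducible finite cover of a dense affine open subset of $S$, the image of a sparse subset of $S'(k)$ is sparse, as one sees by taking norms. Hence we may replace $S$ by such an $S'$ when proving Theorem \ref{main}.

We recall the geometric form of Picard--Vessiot theory (\cite{vdPS}, Chapters 1 and 2; \cite{Kat}, Chapter 2). Let $U=\{q\neq0\}$, and let $Z\subset U\times\GL_n$ be the Zariski closure of the graph of the generic fundamental matrix $\Phi$. It is a right $G$-torsor over $U$, with fiber $G$ at $x=0$. It is tangent to the vector field
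\[
\partial=\frac{\partial}{\partial x}+\sum_{i,j}(MY)_{ij}\frac{\partial}{\partial Y_{ij}},
\]
which commutes with $G$, and its function field is the Picard--Vessiot field. The same holds for the closure $Z(s)$ of the graph of $\Phi_s$, with group $G(s)$. Shrinking $S$, we extend $Z$ to a family $\bZ$ such that each $\bZ_s$ is a $\bG_s$-torsor containing $Z(s)$.

\begin{lem}\label{envelope}
Fix an integer $D$. For $s$ outside a sparse set, every algebraic subgroup $G'\subset\GL_n$ which contains $G(s)$ and is defined by equations of degree at most $D$ contains $\bG_s$.
\end{lem}

\pf Let $s$ have height at most $H$, and let $\mathcal{I}$ be the space of polynomials of degree at most $D$ vanishing on $G'$. The space $k(x)[Y]_{\leq D}$ is a differential module under $\partial$. Its formal horizontal sections are the $f(\Phi_s^{-1}Y)$ with $f\in k[Y]_{\leq D}$. Since $\mathcal{I}$ is stable under left translation by $G(s)$, there is a differential submodule $\mathcal{N}$ whose horizontal sections are those with $f\in \mathcal{I}$. Every element of $\mathcal{N}$ vanishes at $Y=\Phi_s$, because $f(I)=0$, and the fiber of $\mathcal{N}$ at $x=0$ is $\mathcal{I}$. By Lemma \ref{submodule} in the appendix, there is an integer $E\leq H^c$, independent of $s$ and $G'$, such that $\mathcal{I}$ is spanned by polynomials $F(0,Y)$ with
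\begin{equation}\label{rel}
F\in k[x,Y],\qquad \deg_YF\leq D,\qquad\deg_xF\leq E,\qquad F(x,\Phi_s)=0 .
\end{equation}

Now consider the linear map $F\mapsto F(x,\Phi)$ on polynomials over $k(S)$ with the same degree bounds. By Shidlovskii's lemma (\cite{Shi}, Chapter 3), a nonzero series in its image vanishes at $0$ to order at most $cE$. So its kernel is that of a matrix with at most $cE$ rows and columns, whose entries are Taylor coefficients of monomials in $\Phi$. The recursion given by \eqref{ode} shows that these entries are polynomials on $S$ of degree at most $cE$. Choose a nonzero minor $\mu$ of maximal size. It has degree at most $cE^2$.

If $\mu(s)\neq0$, every $F$ as in \eqref{rel} is the specialization of a generic relation whose coefficients are regular at $s$. At $x=0$ a generic relation vanishes on $G$. Hence $F(0,Y)$ vanishes on $\bG_s$, and $\bG_s\subset G'$.\fin

\subsection{Logarithmic differentials}

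We call meromorphic differentials $\eta_1,\ldots,\eta_r$ on a curve \emph{independent} if no nontrivial integral combination of them is of the form $df/f$.

\begin{prop}\label{rankone}
Let $C\to S$ be a smooth projective family of geometrically connected curves. Let $\eta_1,\ldots,\eta_r$ be relative meromorphic differentials which are independent on the geometric generic fiber. Then they are independent on $C_s$ for $s$ outside a sparse set.
\end{prop}

\pf We may suppose that the poles lie on disjoint sections $p_1,\ldots,p_e$, with local coordinates $z_i$, and that the coefficients of the polar parts are regular on $S$. For $(m,n)\in\Z^r\times\Z^e$, put $\eta_m=\sum m_j\eta_j$. Let $\varpi(m,n)$ be the list of coefficients of the polar parts of $\eta_m-n_i\,dz_i/z_i$ at $p_i$, for $1\leq i\leq e$. Thus $\varpi$ is given by a matrix over $k[S]$. Let $\Gamma$ be its kernel in $\Z^{r+e}$, and let $\Gamma_s\supset\Gamma$ be the kernel of its specialization. If $\eta_m=df/f$ on $C_s$, then $(m,n)\in\Gamma_s$ with $n_i=\mathrm{ord}_{p_i}f$.

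We first show that $\Gamma_s=\Gamma$ outside a sparse set. Let $s$ have height at most $H$. The space $\Gamma_s\otimes k$ is cut out by the Galois conjugates of the rows of $\varpi_s$, and at most $r+e$ of them suffice. So its Pl\"ucker point, which is rational, has height at most $H^c$. If $\Gamma_s\neq\Gamma$, it follows that $\Gamma_s\setminus\Gamma$ contains a vector of size at most $H^c$. There are at most $H^c$ such vectors in $\Z^{r+e}\setminus\Gamma$, and each confines $s$ to a hypersurface of bounded degree.

For $(m,n)\in\Gamma$, the operator $d-\eta_m$ is a connection without poles on $\mathcal{O}(-\sum n_ip_i)$. Line bundles with connection are classified by the universal vector extension $\A^\natural$ of the relative Jacobian \cite{MM}. We thus obtain a homomorphism $\sigma:\Gamma\to\A^\natural(S)$, which is injective by hypothesis. Suppose that $\Gamma_s=\Gamma$ and that the $\eta_j$ are dependent on $C_s$. Then the images at $s$ of a basis of $\Gamma$ are linearly dependent. By Theorem \ref{vector} \eqref{relation}, $\sigma(\gamma)$ vanishes at $s$ for some $\gamma\neq0$ of size at most $H^c$.

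Each of these sections is obtained from finitely many fixed ones by $O(\log H)$ additions. So its homogeneous coordinates are given generically by polynomials of degree at most $H^c$. As it is not the zero section, its zeros lie on a hypersurface of degree at most $H^c$. We take the union over $\gamma$.\fin

\subsection{The exceptional set}\mbox{}\medskip

\pfof{Theorem \ref{main}} Let $\mathbb{K}$ be an algebraic closure of $k(S)$, and let $\chi_1,\ldots,\chi_r$ be a basis of the character group of $G^\circ$ over $\mathbb{K}$. The kernel $G^u$ of the surjection $(\chi_j):G^\circ\to\mathbb{G}_m^r$ is a product of finitely many one-parameter unipotent subgroups. The quotient $Z/G^\circ$ is a connected \'etale cover of $U$. Let $C$ be its smooth completion.

For each $j$, choose a rational function $y_j$ on $Z$, invertible at $(0,I)$, on which $G^\circ$ acts by $\chi_j$. This amounts to trivializing a line bundle near a point of $C$. Then
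\[
\eta_j:=\frac{\partial y_j}{y_j}\,dx
\]
is a differential on $C$. These differentials are independent. Indeed, $\sum m_j\eta_j=df/f$ implies that $\prod y_j^{m_j}$ is a constant multiple of $f$, so that $\prod\chi_j^{m_j}=1$.

We replace $S$ by a finite cover of an open subset over which all these objects extend. We can arrange that, for every $s$, the curve $C_s$ is smooth and connected, the functions $y_j$ are invertible at $(0,I)$, and $(\chi_j):\bG_s^\circ\to\mathbb{G}_m^r$ is onto, with kernel $\bG_s^u$ generated by unipotent elements.

We now use a theorem of Hrushovski (\cite{Hru}; see \cite{Fen}, Appendix B). There is $D=D(n)$ such that every algebraic subgroup of $\GL_n$ is contained in a subgroup which has the same unipotent elements and is defined by equations of degree at most $D$. We apply this to $G(s)$. By Lemma \ref{envelope}, $\bG_s^u\subset G(s)$ for $s$ outside a sparse set.

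Suppose that such an $s$ is exceptional. Since $C_s$ is connected, $Z(s)$ dominates it, and so $G(s)$ meets every component of $\bG_s$. Hence $G(s)\cap\bG_s^\circ$ is a proper subgroup of $\bG_s^\circ$ containing $\bG_s^u$. It is therefore killed by $\prod\chi_j^{m_j}$ for some $m\neq0$. But this subgroup is the Galois group of the function field of $Z(s)$ over $k(C_s)$. So the restriction of $\prod y_j^{m_j}$ to $Z(s)$ is a nonzero element $f$ of $k(C_s)$, and $\sum m_j\eta_j=df/f$ on $C_s$. By Proposition \ref{rankone}, $s$ lies in a sparse set.\fin

\pfof{Corollary \ref{bounded}} After translating $x$ by a bounded integer, $0$ is an ordinary point. The equations in question are then specializations of finitely many families \eqref{ode}, at parameters of bounded height. Changing the fundamental matrix does not affect the degree. In each family, Theorem \ref{main} shows that $Z(s)=\bZ_s$ for all such parameters outside a proper closed subset, and the degrees of the $\bZ_s$ are bounded. We conclude by noetherian induction. The last assertions follow because $G(s)$ is a fiber of $Z(s)$, and algebraic solutions are fixed by $G(s)^\circ$.\fin

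\begin{rem}
Because of the noetherian induction, this proof does not show that $D$ is polynomial in $H$.
\end{rem}

\section{Torsion points on subvarieties of additive extensions}

Let $S$ be smooth, and let $X\subset\A$ be an irreducible closed subvariety over $k$ such that $\bigcup_N[N]X$ is dense in $\A$. We use the following two results about the generic real rank of the Betti map on $X$, which is at most $2\dim X$.
\begin{itemize}
\item If the torsion points are dense in $X$, this rank is $2g$ (\cite{GH}, Theorem 1.3).
\item If this rank is $2\dim X$, then $h(s)\leq c\big(\hat h(Q)+1\big)$ for all algebraic points $Q$ of a dense open subset of $X$, where $s$ is the image of $Q$ in $S$ (\cite{DGH}, Theorems 1.6 and B.1).
\end{itemize}

\pfof{Theorem \ref{rmm}} We shrink $S$ so that it is smooth and as in Section \ref{setup}. Let $X$ be the closure of the image of $W$ in $\A$, and suppose that $\dim W\leq g$. By the first result, $\dim W=\dim X=g$. So $W\to X$ is finite over a dense open set, and the second result applies. By \eqref{heights}, $W$ contains a dense set of torsion points of bounded height.

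We apply Proposition \ref{key} to each such point $P$, taking for $N$ a large multiple of its order. Either $\G_s$ is split, or a bounded multiple of $\bar P$ lies in a proper abelian subvariety of $\A_s$ of bounded degree. Both conditions are constructible, so one of them holds at the geometric generic point of $W$.

In the first case, $\G=\A\times\Ga$ over a dense open subset of $S$. The torsion points, and hence $W$, then lie in $\A\times\{0\}$. In the second case, the abelian subvariety is defined over a finite extension of $k(S)$, so all the $[N]X$ lie in one proper closed subset of $\A$. Both conclusions contradict the density of $\bigcup_N[N]W$.\fin

\section{Appendix: degrees of differential submodules}

This section proves the degree bound used in Lemma \ref{envelope}. The argument, by local exponents and the residue theorem, is classical (cf.\ \cite{BRS}). We include it to show that only the absolute height enters.

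\begin{lem}\label{submodule}
Given $n$ and $d$, there is a constant $c$ with the following property. Consider a connection on $k(x)^n$ whose matrix has entries of degree at most $d$, with coefficients of height at most $H$. Then every differential submodule has a basis of polynomial vectors of degree at most $H^c$ whose values at $0$ are linearly independent.
\end{lem}

\pf It suffices to bound the degrees of the Pl\"ucker coordinates, written as coprime polynomials. Indeed, one of them is nonzero at $0$, and Cramer's rule then gives the basis. Passing to an exterior power, we may suppose that the submodule is a line. It then has a horizontal generator $w=\epsilon\,(v_1,\ldots,v_n)$, with $v_i\in k(x)$ and $\epsilon'/\epsilon\in k(x)$.

Each nonzero coordinate $w_i$ satisfies a scalar equation $L_i$ of bounded order and degree, with coefficients of height at most $H^c$. Let $\Xi$ consist of $\infty$ and the singular points of all the $L_i$. We claim that the residues of $dw_i/w_i$ at the points of $\Xi$ have height at most $H^c$.

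Let $z$ be the standard coordinate at such a point. Write $L_i=\sum a_j(z)\vartheta^j$, with $\vartheta=z\,d/dz$ and Laurent polynomials $a_j$. Suppose that $\vartheta w_i/w_i=\alpha z^{-e}+\cdots$, with $\alpha\neq0$ and $e\geq1$. Then $\vartheta^jw_i/w_i=\alpha^jz^{-je}+\cdots$. So the minimum of $\mathrm{ord}\,a_j-je$ is attained at least twice, which bounds $e$. Moreover, $\alpha$ is a root of a nonzero polynomial whose coefficients are initial coefficients of the $a_j$, so it has height at most $H^c$. Replacing $\vartheta$ by $\vartheta+\alpha z^{-e}$ in $L_i$ removes this term from the logarithmic derivative. After boundedly many steps no pole remains, and the residue is a root of the indicial polynomial. This proves the claim.

Outside $\Xi$, the residues of $dw_i/w_i$ are nonnegative integers. By the residue theorem their sum is an integer of height at most $H^c$, so it is at most $H^c$. At a point of $\Xi$, the order of the rational function $w_i/w_j$ is an integer and a difference of two residues, so its absolute value is also at most $H^c$. Hence $v_i/v_j=w_i/w_j$ has degree at most $H^c$.\fin

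\end{document}
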